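# Optimal Community Recovery via Provable Belief Propagation from Uniformly Random Messages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decelle, Krzakala, Moore and Zdeborová conjectured that belief propagation (BP), started from random messages, recovers the communities of a sparse stochastic block model as accurately as any estimator. Existing proofs of optimality start BP from an informative estimate. We prove the conjecture for two symmetric communities at every signal-to-noise ratio above the Kesten–Stigum threshold, provided that the average degree exceeds a constant depending on that ratio. The initial messages may be independent and uniform, and $O(\log n)$ iterations suffice. In a first stage, a signal of size $n^{-1/2}$ grows exponentially inside noise of constant size. In a second stage, the beliefs approach their optimal law. The main tool is a hierarchy of leave-one-out estimates that justifies state evolution long after the computation tree has wrapped around the graph.

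## I. Introduction

The stochastic block model [1] is the standard model of a network with hidden communities. For bounded average degree, Decelle et al. [2] made two predictions about the symmetric two-community case. First, recovery better than chance is possible exactly above the Kesten–Stigum threshold. Second, BP started from random messages attains the best possible accuracy.

One line of work settled the first prediction. Impossibility was proved in [3], and algorithms based on path counts or on linearized BP reach the threshold [4]–[7]. A second line concerns accuracy. Mossel, Neeman and Sly [8] obtained the optimal accuracy at large signal-to-noise ratio by refining a preliminary partition with local runs of BP. Yu and Polyanskiy [9] extended this to all parameters. Recently, Hopkins et al. [10] proved optimality for BP initialized from a non-backtracking eigenvector.

In all these optimality results, another algorithm finds the signal first. The conjecture for BP with uniformly random messages is stated in [8, Sec. 1.2], whose authors knew of no approach to it; see also [11]. Such a start has overlap of order $n^{-1/2}$ with the truth, and amplifying it can take many times the diameter of the graph. Meanwhile the messages have constant size, so neither tree approximation nor linearization applies.

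Random initialization is better understood for dense Gaussian data. Chen, Chi, Fan and Ma [12] analyzed gradient descent for phase retrieval, and Dong, Shi and Ding [13] analyzed Wirtinger flow for blind over-the-air computation. They follow a signal component and a perpendicular component through an approximate state evolution. They justify it with leave-one-out sequences, including differences of such differences. Approximate message passing from a random start is treated in [14], [15], again for Gaussian matrices.

This paper carries the strategy of [12], [13] to graphs of bounded average degree. The run of BP splits into two stages:

- Stage I: the beliefs are essentially noise, but their signal component grows faster than the effect of deleting a vertex, and it reaches constant size in $O(\log n)$ iterations.
- Stage II: the empirical law of the beliefs contracts to the optimal law.

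Here the effect of deleting a vertex grows exponentially in time, so we must control leave-one-out responses of all orders up to a large constant. The cavity viewpoint comes from spin glass theory [16], and the large-degree Gaussian limit is familiar from [17]. The use of self-improving high-probability bounds is borrowed from random matrix theory [18].

*Notations.* We write $\zeta$ for a standard normal variable and $\langle f\rangle=n^{-1}\sum_u f_u$, where the sum is over vertices. Constants in $O(\cdot)$ never depend on $d$ or $n$, and $O(\theta)$ means $O(|\theta|)$. Limits are taken as $n\to\infty$ with $d$ fixed, and w.h.p. means with probability tending to one. All walks are non-backtracking. Functions, products and inequalities act on vectors entrywise.

## II. Problem Formulation

### A. The Sparse Block Model

Let $V$ have $n$ vertices with independent uniform labels $\sigma_u\in\{\pm1\}$. The graph $G$ contains each edge $uw$ independently with probability
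$$p_{uw}=d(1+\theta\sigma_u\sigma_w)/n .$$
We also write $p_{\pm w}=d(1\pm\theta\sigma_w)/n$. The signal-to-noise ratio is $\lambda=d\theta^2$, and the Kesten–Stigum threshold is $\lambda=1$.

### B. Optimal Accuracy

Take a Poisson$(d)$ Galton–Watson tree with a uniform root label $\sigma_o$. Each child copies its parent's label with probability $(1+\theta)/2$. Let $X^\star$ be the limit, as $k\to\infty$, of the conditional mean of $\sigma_o$ given the tree and the labels at depth $k$. By [8, Theorem 2.8], every estimator $\hat\sigma(G)\in\{\pm1\}^V$ satisfies
$$|\langle\sigma\hat\sigma\rangle|\le \mathbb E|X^\star|+o(1)\quad\text{w.h.p.}\tag{1}$$

## III. Main Approach

### A. Randomly Initialized Belief Propagation

A *coordinate* is a vertex $u$ or a directed edge $u\to v$. In both cases $u$ is its *sender*. Define
$$(Bz)_u=\sum_{w\sim u}z_{w\to u},\qquad (Bz)_{u\to v}=\sum_{w\sim u,\ w\ne v}z_{w\to u},$$
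and $\psi(z)=\operatorname{artanh}(\theta\tanh z)$. With parallel updates, the BP equations of [2] read
$$Z^{t+1}=B\psi(Z^t)-d\theta\langle x^t\rangle\mathbf 1,\qquad x^t=\tanh Z^t.\tag{2}$$
The initial values $Z_i^0=\xi_i$ are i.i.d., with a symmetric density of finite Fisher information. Uniformly random messages correspond to the density $\frac12\operatorname{sech}^2$.

### B. Theoretical Analysis

**Theorem 1.** Fix $\lambda>1$ and the law of $\xi$. There are constants $d_0,\gamma_0$ such that the following holds for all fixed $d\ge d_0$, $\theta=\pm\sqrt{\lambda/d}$ and $\gamma\ge\gamma_0$, with $T=\lfloor\gamma\log n\rfloor$.

1. For a random sign $\omega$, the empirical law of $(\sigma_u,\omega x_u^T)$ converges weakly, in probability, to the law of $(\sigma_o,X^\star)$.
2. BP attains the bound (1): in probability, $|\langle\sigma\operatorname{sign}x^T\rangle|\to\mathbb E|X^\star|$.

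The ratio $\lambda$ may be arbitrarily close to the threshold, and the degree does not grow with $n$. The theorem does not cover $d<d_0$, and it makes no claim about $t\to\infty$ at fixed $n$.

## IV. Dynamics Analysis

The proof has the following steps.

1. **Stage I.**
   - *Population-level state evolution.* In the Gaussian limit, the signal rate exceeds the square of the perturbation rate (Section IV-A).
   - *Approximate state evolution.* BP follows this limit, and so does its response to a change of the signal (Section IV-B).
   - *Leave-one-out arguments.* These justify the previous step (Section IV-C and the appendices). Escape from the uninformative region follows (Section IV-D).
2. **Stage II.** A local contraction identifies the limit (Section IV-E).

Throughout, we condition on labels with $|\sum_u\sigma_u|\le n^{2/3}$, which holds w.h.p.

### A. Dynamics of Population-level State Evolution

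The signal and the energy of the beliefs are $m_t=\langle\sigma x^t\rangle$ and $q_t=\langle(x^t)^2\rangle$. Their population recursion is
$$\Psi(m,q)=(\mathbb E\tanh y,\ \mathbb E\tanh^2y),\qquad y=\lambda m+\sqrt{\lambda q}\,\zeta .$$

**Lemma 1.**

(a) The map $q\mapsto\Psi_2(0,q)$ has a fixed point $q_g>0$ that attracts $(0,1]$, with derivative in $(0,1)$. At $(0,q_g)$,
$$1\le\rho_g^2:=\lambda\mathbb E\operatorname{sech}^4y<\nu_g:=\lambda\mathbb E\operatorname{sech}^2y .$$

(b) $\Psi$ has a linearly stable fixed point $(q_*,q_*)$ that attracts $(0,1]^2$. At this point $\lambda\mathbb E\operatorname{sech}^4y<1$ and $|\partial_q\Psi_2|<1$.

*Proof.* (a) The map is increasing, and $\Psi_2(0,q)/q$ decreases strictly from $\lambda$. This gives $q_g$ and its attraction. The derivative at $q_g$ is
$$\mathbb E[y\tanh y\operatorname{sech}^2y]\,/\,\mathbb E\tanh^2y\in(0,1).\tag{3}$$
The Gaussian Poincaré inequality gives $q_g\le q_g\rho_g^2$.

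(b) Put $r=m/q$. For odd $g$ we have $\mathbb Eg(y)=\mathbb E[g(y)\tanh ry]$. The next ratio is therefore $\mathbb E[\tanh y\tanh ry]/\mathbb E\tanh^2y$, which lies strictly between $r$ and $1$ unless $r=1$. Also $\Psi_2(m,q)\ge\Psi_2(0,q)$, so $q$ stays away from zero along an orbit. Hence $r\to1$.

On the invariant diagonal, write $\Psi=(f(q),f(q))$. There $x=\tanh y$ is the posterior mean of a sign observed in Gaussian noise. Comparison with the best linear estimator gives $f(q)\ge\lambda q/(1+\lambda q)$. With $a=\mathbb E(1-x^2)^2$ and $v=\mathbb Ex^2(1-x^2)$, the Jacobian on the diagonal is
$$\lambda\begin{pmatrix}a+v&-v\\2v&a-2v\end{pmatrix}.$$
In particular $f'=\lambda a>0$. At any positive fixed point, $\lambda a<\lambda(1-q)\le1$. So there is exactly one such point, and it attracts compact subsets of the positive diagonal uniformly. It therefore attracts all the orbits above.

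The other eigenvalue, $\lambda(a-v)$, is the derivative of the ratio map at $r=1$. This is again the expression (3). Thus $v<a$, and $|a-2v|\le a$. ∎

Fix $\rho,\nu$ with $\rho_g^2<\rho^2<\nu<\nu_g$. Choose $\delta\in(0,1/100)$ so that
$$T_0=\lceil(\tfrac12+\delta)\log n/\log\nu\rceil\quad\text{satisfies}\quad\rho^{T_0}\le n^{1/4-3\delta}.$$
Set $\gamma_0=1/\log\nu$ and
$$\Lambda_t=\rho^{\min(t,T_0)}n^{\delta(t-T_0)_+/T},\qquad\varrho_t=\Lambda_t/\Lambda_{t-1}.$$
Then $\Lambda_T\le n^{1/4-2\delta}$, and $\varrho_t\ge\min(\rho,e^{\delta/\gamma})>1$.

### B. Dynamics of Approximate State Evolution

We make the mean fields free parameters. Let $H=G[U]$ be an induced subgraph. Given *inputs* $h^t=(h^t_+,h^t_-)$ and *fields* $\phi_u^t$, define for each coordinate $i$ with sender $u$
$$
\begin{aligned}
Z_i^0&=\xi_i+h^0_{\sigma_u},\\
Z_i^t&=(B\psi(Z^{t-1}))_i-\sum_{w\in U}p_{uw}\psi(Z_w^{t-1})+h^t_{\sigma_u}+\phi_u^t .
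\end{aligned}\tag{4}
$$
BP is the case $U=V$, $\phi=0$, $h^0=0$ and $h^t_\pm=a_t\pm b_t$, where
$$
\begin{aligned}
a_{t+1}&=d\langle\psi(Z^t)-\theta x^t\rangle=O(\theta),\\
b_{t+1}&=d\theta\langle\sigma\psi(Z^t)\rangle=\lambda m_t+O(\theta).
\end{aligned}\tag{5}
$$

Let $y=h_\sigma+\sqrt{\lambda q}\,\zeta$ with $\sigma$ a uniform sign, and put
$$\mathcal Q(h,q)=\mathbb E\tanh^2y,\qquad \mathcal R(h,q)=\max\{(\lambda\mathbb E\operatorname{sech}^4y)^{1/2},\,|\partial_q\mathcal Q|\}.$$
Call $(0,q_g)$ the *noisy state*, and call $(\pm(\lambda q_*,-\lambda q_*),q_*)$ the *informative states*. By Lemma 1 there are small $\eta,\eta_0>0$ with the following properties, distances being in the maximum norm.

- Within $2\eta_0$ of an informative state, $\mathcal R\le1-4\eta$.
- Within $2\eta_0$ of the noisy state, $\mathcal R\le(1-4\eta)\rho$, $|\partial_q\mathcal Q|\le1-\eta$ and $\lambda\mathbb E\operatorname{sech}^2(\sqrt{\lambda q}\,\zeta)\ge\nu+\eta$.

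**Definition 1.** An input sequence ending by time $T$ is *admissible* if $|h^0|\le n^{-1/2}$, $|h^t|\le2\lambda$, and there are numbers $\bar q_t\in[0,1]$ with
$$\bar q_0=\mathbb E\tanh^2\xi,\qquad|\bar q_t-\mathcal Q(h^t,\bar q_{t-1})|\le\eta_1,$$
for which all but $k_0$ times are good. Time $t$ is *good* if $(h^t,\bar q_{t-1})$ is within $\eta_0$ of an informative state, or if $t\le T_0$ and it is within $\eta_0$ of the noisy state.

By Lemma 1(a) there is $k_1$ such that, for every small $\eta_2$, inputs bounded by $\eta_2$ make all times in $(k_1,T_0]$ good. We choose the constants in the order $\eta_2$, then $k_0>k_1$, then $\eta_1$, then $d_0$.

**Lemma 2.** Let $U=V$ and $\phi=0$. W.h.p. the following hold simultaneously for all admissible inputs and all times in their range.

(a) Fix a smooth $g$ that is bounded together with its derivatives. For $t\ge1$, the average of $g(Z_u^t)$ over the class $\sigma_u=\pm1$ equals
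$$\mathbb Eg(\mathsf Z_\pm)+o(1)=\mathbb Eg\big(h^t_\pm+\sqrt{\lambda q_{t-1}}\,\zeta\big)+O(\theta).\tag{6}$$
Here $\mathsf Z_\pm=h^t_\pm+\sum_w(N_w-p_{\pm w})\psi(Z_w^{t-1})$, and the expectation is over fresh independent $N_w\sim\mathrm{Poisson}(p_{\pm w})$.

(b) Suppose all $|h^s|\le\eta_2$ and $t\le T_0$. Let $\dot Z$ be the derivative of $Z$ in a direction $\dot h$, and let $\Sigma_t=\sum_{s\le t}\rho^{t-s}|\dot h^s|$. Then $\langle|\dot Z^t|\rangle=O(\Sigma_t)$ and
$$\lambda\langle\sigma\operatorname{sech}^2(Z^t)\dot Z^t\rangle=\nu_t\,\frac{\dot h^t_+-\dot h^t_-}{2}+O\big((\eta_2+|\theta|)\Sigma_t\big).$$
The numbers $\nu_t$ are bounded below by a positive constant, and $\nu_t\ge\nu+\eta$ for $t>k_1$. The constants do not depend on $\eta_2$ or $k_0$.

*Proof.* See Appendix C. ∎

### C. Leave-one-out Approach

Let $A\subset U$, and let $\partial A$ be the set of its outside neighbors. Suppose each $w\in\partial A$ has a unique neighbor $\hat w\in A$. Define perturbations of the fields and inputs by
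$$\chi_w^s=\psi(Z^{s-1}_{\hat w\to w}),\qquad\chi^s_\pm=-\sum_{u\in A}p_{\pm u}\psi(Z_u^{s-1}).$$
Induction on $t$ gives the exact identity
$$Z_i^t(H;\phi,h)=Z_i^t\big(H-A;(\phi,h)+\chi\big)\tag{7}$$
for coordinates $i$ of $H-A$. For $t\ge1$, the message $Z^t_{w\to\hat w}(H)$ equals the right side at $i=w$, with $\chi_w^t$ omitted. Dropping $\chi$ altogether gives the *leave-out sequence*, which is independent of the edges touching $A$.

To compare the two sequences we bound derivatives. A *port* is one of the variables $\phi_v^s$ (local) or $h_\pm^s$ (global). Its *age* at time $t$ is $t-s$. Put
$$R=\lfloor(\tfrac12-\delta)\log_dn\rfloor,\qquad\varepsilon=|\theta|^R,\qquad D=4d|\theta| .$$
For large $d$,
$$\varepsilon\ge n^{-1/4},\qquad\varepsilon\Lambda_T\le n^{-\delta},\qquad D^R\le n\varepsilon.\tag{8}$$
Let $\mathbf 1_v$ indicate the coordinates with sender $v$, and define
$$e^v_a=(|\theta|B)^a\mathbf 1_v+\varepsilon D^{a-R}\mathbf 1\quad(a<R),\qquad e_a^v=\varepsilon\mathbf 1\quad(a\ge R).$$
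We call the term $(|\theta|B)^a\mathbf 1_v$ the *wave* and the constant term the *floor*.

A vertex set is *separated* if its pairwise distances exceed $2R$. Let $S$ be a list of ports with times $s_j$, repetitions allowed. Some local ports of $S$, at distinct and separated vertices $v_j$, may be *marked*. For $t\ge\max s_j$, the *envelope* is
$$\mathcal E_S^t=\prod_{j\in S}\frac{\Lambda_t}{\Lambda_{s_j}}\prod_{j\text{ marked}}e^{v_j}_{t-s_j}.$$
It is constant across coordinates once $t\ge t_S:=\max_j(s_j+R\,1_{j\text{ marked}})$.

The bounds will hold uniformly over *configurations*. A configuration consists of a deterministic $U$ omitting at most $C\sqrt n$ vertices, fields supported on at most $C$ vertices, and inputs within $Cn^{-1/2}$ of an admissible sequence. We write $X\prec Y$ if, for all $C,\iota>0$ and all large $n$,
$$\mathbb P(H\text{ is tame and }|X|>n^\iota Y)\le\exp(-\log^Cn)$$
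for every configuration. Tameness is defined in Appendix A. Other geometric hypotheses, such as separation, are part of the event. The relation $\prec$ absorbs powers of $\log n$ and constants depending on $d$.

Fix an integer $K$ with $\varrho_t^K\ge D$ for all $t$.

**Lemma 3.** For $1\le|S|\le K$ and $t\le T$, we have $|\partial_SZ^t|\prec\mathcal E_S^t$.

*Proof.* See Appendices A–C. ∎

### D. Escape in Stage I

For $|z|\le n^{-1/2}$, run BP from $\xi_i+z\sigma_u$, where $u$ is the sender of $i$. This is (4)–(5) with $a_0=0$ and $b_0=z$. These shifted runs take the place of the random-sign sequences of [12], [13]. Say that $z$ *lingers* if $|h^t|\le\eta_2$ for all $t\le T_0$.

Suppose $z\ne z'$ both linger, and let $\dot h_\pm=\dot a\pm\dot b$ be the difference of their inputs. The segment between the two inputs is admissible. Integrating Lemma 2(b) along it and using (5) gives
$$\dot b_{t+1}=\bar\nu_t\dot b_t+O(\eta'\Sigma_t),\qquad\dot a_{t+1}=O(\eta'\Sigma_t),$$
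where $\eta'=\eta_2+|\theta|$ and $\bar\nu_t$ is an average of $\nu_t$. The ratio $r_t=\Sigma_t/|\dot b_t|$ thus satisfies $r_0=1$ and
$$r_{t+1}\le1+\frac{(\rho+O(\eta'))\,r_t}{\bar\nu_t-O(\eta')\,r_t}.$$
Since $\bar\nu_t\ge\nu+\eta>\rho$ after $k_1$ steps, $r_t$ stays bounded when $\eta'$ is small. Decreasing $\eta'$ further gives $|\dot b_t|\ge c\nu^t|z-z'|$ for some $c>0$. Taking $t=T_0$ yields $|z-z'|=O(n^{-1/2-\delta})$.

So w.h.p. at most one of the shifts $z=jn^{-1/2-\delta/2}$, $1\le j\le\log n$, lingers. Given $G$, finite Fisher information shows that each of these shifts changes the law of the initialization by $o(1)$ in total variation. Hence
$$\mathbb P(0\text{ lingers})\le1/\lfloor\log n\rfloor+o(1).$$
Thus w.h.p. BP has a first time $\tau\le T_0$ with $|h^\tau|>\eta_2$.

### E. Stage II and Proof of Theorem 1

As long as the inputs of BP are admissible, (5) and (6) give
$$(m_t,q_t)=\Psi(m_{t-1},q_{t-1})+O(\theta).$$
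Up to a global sign, $m_{\tau-1}\ge\eta_2/(2\lambda)$, and always $q_t\ge m_t^2$.

Choose a small convex neighborhood $\mathcal B$ of $(q_*,q_*)$ and a norm $|\cdot|_*$ in which the Jacobian of $\Psi$ is a uniform contraction on $\mathcal B$. By Lemma 1(b) and compactness, there is $k_2$ such that, for large $d$, any such approximate orbit stays in $\mathcal B$ from time $\tau+k_2$ on. Set $k_0=k_1+k_2+2$. Induction on $t$, with $\bar q_t=q_t$ for $t\ge1$, now shows that the inputs of BP are admissible up to time $T$.

Let $\mu^t=(\mu^t_+,\mu^t_-)$ be the empirical laws of $x_u^t$ in the two classes. By the first expression in (6), $\mu^t=\Phi(\mu^{t-1})+o(1)$ uniformly in $t$. Here $\Phi(\mu)_\sigma$ is the law of $\tanh\mathsf Z$, where
$$\mathsf Z=\sum_l\operatorname{artanh}(\theta x_l)-\frac{d\theta}2\int x\,(\mu_++\mu_-)(dx),$$
and $(x_l)$ is a Poisson process of intensity $\frac d2\sum_\pm(1\pm\theta\sigma)\mu_\pm$. The error is measured in the norm $\|\mu\|=\max_\pm\sup_{j\ge1}j^{-1}|\int x^jd\mu_\pm|$, which metrizes weak convergence.

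For each $k$, the function $w\mapsto\mathbb E\tanh^k(\mathsf Z+\operatorname{artanh}w)$ is analytic and bounded by one on the unit disc. Its Taylor coefficients therefore satisfy $|c_j|\le1$. Differentiate in a direction $\dot\mu$, with corresponding increments $\dot m,\dot q$. The terms of order $d\theta$ cancel, and the $k$-th moment of $\Phi(\mu)_\sigma$ has derivative
$$\lambda\sigma c_1\dot m+\lambda c_2\dot q+O(\theta)\|\dot\mu\|,$$
uniformly in $k$. For $k=1,2$, the Gaussian approximation in (6) identifies the coefficients with the Jacobian of $\Psi$, up to $O(\theta)$. For a small $c>0$ and large $d$, the map $\Phi$ thus contracts the norm $|(\dot m,\dot q)|_*+c\|\dot\mu\|$ on the convex set $\{\mu:(m,q)\in\mathcal B\}$.

The pair $\mu^\star$ of conditional laws of $X^\star$ given $\sigma_o$ is a fixed point of $\Phi$, with $m=q=\mathbb E(X^\star)^2$. The estimator $W=(d\theta)^{-k}\sum_{\text{depth }k}\sigma_v$ has $\mathbb E\sigma_oW=1$ and $\mathbb EW^2\le\lambda/(\lambda-1)$. Hence $q\ge1-1/\lambda$. Also $q=f(q)+O(\theta)$, so $(q,q)\in\mathcal B$ for large $d$. Since $T-T_0\to\infty$, the contraction gives $\mu^T\to\mu^\star$. This is claim 1.

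For claim 2, write $\operatorname{sign}x^T=f_1+f_2$, where $f_1$ is the part on $\{|x^T|>c\}$ and $c>0$ is not an atom of $|X^\star|$. Claim 1 gives $|\langle\sigma f_1\rangle|\ge\mathbb E|X^\star|-c-o(1)$. Applying (1) to both estimators $f_1\pm f_2$ gives $|\langle\sigma f_2\rangle|\le c+o(1)$. Let $c\to0$. ∎

## V. Conclusion

At every signal-to-noise ratio above the Kesten–Stigum threshold and every sufficiently large constant degree, BP finds the signal from uniformly random messages and attains the optimal accuracy. The proof works because $\rho_g^2<\nu_g$: the signal reaches constant size while leave-one-out errors are still polynomially small. It does not cover small degrees, sequential updates, or more than two communities.

## Appendix A. Preliminaries

An *ear* of a vertex set is a walk of length at least two whose endpoints lie in the set and whose other vertices do not. Put $L=\lfloor(1-\delta)\log_dn\rfloor$. A graph is *tame* if the following hold for a suitable constant $C_0$.

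- **(G1)** For $j\le T$, at most $d^j\log^{C_0}n$ walks of length $j$ start at any vertex, and there are at most $n(2d)^j$ in total.
- **(G2)** At most $\log^{C_0}n$ walks of length at most $L$ join any two vertices.
- **(G3)** Any $K+1$ vertices lie in a set of size at most $C_0\log n$ with no ear of length at most $L$. We call such a set a *hull*.
- **(G4)** At most $n^{1-\delta}$ vertices start a closed walk of positive length at most $2R+2$.

These properties pass to induced subgraphs. To see that $G$ is tame w.h.p., we use two standard facts [6, Sec. 9]. W.h.p., all spheres of radius $j$ have size at most a constant times $d^j\log n$, and no ball of radius $\frac15\log_dn$ contains two cycles.

For (G3), keep adjoining ears, each cut off when it first meets the current set or itself. Each adds one more edge than vertices. It therefore multiplies the expected number of constructions by at most $d^Ln^{-1+o(1)}\le n^{-\delta+o(1)}$. After $\lceil(K+2)/\delta\rceil$ ears this expectation is $o(1)$. The same first-moment count gives (G4).

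A walk in (G2) stays inside a hull of its endpoints. Cut it into boundedly many pieces of length at most $\frac15\log_dn$. Each piece has at most two choices given its length and endpoints, which proves (G2). The first part of (G1) follows from (G2) and the sphere bound, after cutting into pieces of length at most $L$. The second part follows from the first when $2^j\ge\log^{C_0}n$, and from Chebyshev's inequality for smaller $j$.

Bounds of the form $\prec$ extend in two ways.

- **(P1)** They hold simultaneously over all ports, all inputs, all bounded fields on boundedly many vertices, and all deletions of logarithmically many vertices. Indeed, derivatives of bounded order are polynomially bounded on tame graphs, by (10) and (11) below. So a net of size $\exp(\operatorname{polylog}n)$ suffices.
- **(P2)** They hold in $H-A$ when $|A|\le\sqrt n$ and $A$ is the union of a set $A_0$ of logarithmic size and a ball of $H-A_0$. For fixed $A_0$ and center, exploring the ball reveals no edge of $H-A$.

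**Lemma 4.** Let $H$ be tame, $k=|S|\le K+1$ and $X^t=\partial_SZ^t$. Suppose that, up to time $t$, each nonempty proper sublist $S'$ satisfies $|\partial_{S'}Z|\le M\mathcal E_{S'}$, where $M\ge1$. Then the following hold deterministically, with $\prec$ hiding only powers of $\log n$.

(a) $|X^t|\prec M^k\mathcal E_S^t$ if $t\le t_S$ or $k=K+1$.

(b) $|X^t|\prec D^b(M^k+M')\mathcal E_S^t$ if $|X^{t-b}|\le M'\mathcal E_S^{t-b}$.

*Proof.* We have $|\psi'|\le|\theta|$ and $|\psi^{(j)}|\le C_j|\theta|$. Envelopes multiply over partitions of $S$. So for $s\ge\max s_j$, the chain rule gives
$$\Xi^s:=\partial_S\psi(Z^s)=\psi'(Z^s)X^s+\Delta^s,\qquad|\Delta^s|\le C_k|\theta|M^k\mathcal E_S^s .\tag{9}$$
With $Jz=|\theta|(Bz+2d\langle z\rangle\mathbf 1)$, it follows that
$$|X^{s+1}|\le J\big(|X^s|+C_kM^k\mathcal E_S^s\big).\tag{10}$$
At time $\max s_j$, the vector $X$ vanishes if $k\ge2$ and is an indicator if $k=1$.

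Expand $J^b$ into $2^b$ terms. By (G1), (G2) and (8),
$$J^b\mathbf 1\prec D^b,\qquad J^a\mathbf 1_v-(|\theta|B)^a\mathbf 1_v\prec D^a/n,\qquad J^a\mathbf 1_v\prec D^{(a-R)_+}e_a^v .\tag{11}$$
Waves of different marked ports have disjoint supports. Thus $\mathcal E_S^{t-b}$ is a sum of products of floors, each product containing at most one wave. Floors are nondecreasing in time, so (11) gives $J^b\mathcal E_S^{t-b}\prec D^b\mathcal E_S^t$. This proves (b).

If $k=K+1$, the growth of $\Lambda^k$ absorbs $D^b$. If a marked port has age at most $R$ at time $t$, then either its wave propagates without loss, or its floor grows by $D^b$ and absorbs the loss. The only other case with $t\le t_S$ is $t=\max s_j$. Summing (10) proves (a). ∎

## Appendix B. Leave-out Estimates

Put $\kappa=\delta/(4(K+2))$ and $\alpha=\kappa/(100K)$. In this appendix all times are at most $t_*$, and we assume
$$|\partial_SZ^t|\prec n^\alpha\mathcal E_S^t\qquad(1\le|S|\le K).\tag{12}$$

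**Lemma 5.** The following hold simultaneously for all separated $P$ with $|P|\le2n^\kappa$, all $S$ whose marked vertices lie in $P$, and all $\chi$ that change fields on $P$ by at most $1$ and inputs by at most $n^{-1/2}$.

(a) At $(\phi,h)+\chi$, the bound (12) holds. It also holds for $|S|=K+1$, with the factor $n^{(K+1)\alpha}$.

(b) For $1\le|S|\le K$ and each coordinate $i$, the fields of $\chi$ can be switched off outside $K+1$ vertices at a cost $\prec n^{-\kappa}\mathcal E_S^t(i)$ in $\partial_SZ_i^t$.

By (b) and (P1), any improved bound $\prec M\mathcal E_S^t$ with $M\ge1$ that holds for configurations also holds at $(\phi,h)+\chi$.

*Proof.* Let $M(z)$ be the largest ratio $|\partial_SZ_i^t|/\mathcal E_S^t(i)$ over $1\le|S|\le K$ and all $\chi$ with fields at most $z$. By Lemma 4(a), the ratios of order $K+1$ are $\prec(1+M(z))^{K+1}$.

Keep the fields at the marked vertices, and at the vertex of $P$ within distance $R$ of the sender of $i$, if there is one. Decrease the other fields linearly to zero. Each derivative along this path adds a port that can be marked and has no wave at $i$. The change, relative to $\mathcal E_S^t(i)$, is therefore
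$$\prec|P|\,T\varepsilon\Lambda_T\,(1+M(z))^{K+1}.$$
By (P1) and (8), $M(z)\le M_0+n^{2\kappa-\delta}(1+M(z))^{K+1}$, where $M(0)\le M_0\prec n^\alpha$. Continuity in $z$ gives $M(1)\le M_0+1$. Both claims follow. ∎

Call $A$ *clean* if $|A\cup\partial A|\le n^\kappa$ and $A$ has no ear of length at most $2R+2$. Then (7) applies. Moreover, no walk in $H-A$ of length between $1$ and $2R$ has both ends in $\partial A$.

**Lemma 6.** Let $A$ be deterministic or as in (P2). Suppose it is clean and at distance more than $2R+1$ from the marked vertices. For $0\le|S|\le K$, $t\ge\max(t_S,1)$ and $w\in\partial A$,
$$|\partial_SZ^t_{w\to\hat w}(H)-\partial_SZ_w^t(H-A)|\prec n^{-2\kappa}\mathcal E_S^t ,$$
where $\mathcal E_\emptyset=1$. The same bound compares $H$ and $H-A$ at any coordinate not reached by a wave from $\partial A$.

*Proof.* Differentiating (7) gives a sum of terms
$$\big(\partial_{S_0}\partial_{y_1}\cdots\partial_{y_b}Z^t\big)\big(H-A;(\phi,h)+\chi\big)\prod_{l=1}^b\partial_{S_l}\chi_{y_l}.\tag{13}$$
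Here $S=S_0\sqcup\dots\sqcup S_b$ with $S_l\neq\emptyset$ for $l\ge1$, and each $y_l$ is a global port or a port on $\partial A$. Bound the outer derivative by Lemma 5, and the inner factors by (9) and (12). No marked wave reaches $A$.

If some $y_l$ is local, mark one such port. This gains a factor $\varepsilon$. A global $y_l$ gains $2d|A|/n$ from the definition of $\chi_\pm$. The terms with $b\ge1$ therefore total $\prec n^{K\kappa+(K+1)\alpha}\varepsilon\,\mathcal E_S^t$.

In the term $b=0$, remove $\chi$ by the mean value theorem, again marking the new port when it is local. This costs $\prec n^{\kappa+(K+1)\alpha}\varepsilon\Lambda_T\mathcal E_S^t$. Now use (8). ∎

Call a vector $Y=Y(H)$ *stable* if $|Y|\prec n^{\kappa/100}$ and it satisfies the comparisons of Lemma 6, with error $n^{-\kappa}$, at incoming messages and at vertices not reached from $\partial A$. Examples are $\psi(Z^t)$ for $t\ge1$, and $X^t/\mathcal E_S^t$ and $\Xi^t/\mathcal E_S^t$ for $t\ge\max(t_S,1)$.

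**Lemma 7.** Let $Y$ be stable.

(a) Put $\tilde Y_u=(BY)_u-\sum_wp_{uw}Y_w$ and $\mathsf Y_\pm=\sum_w(N_w-p_{\pm w})Y_w$, with the same $N_w$ as in $\mathsf Z_\pm$. For bounded Lipschitz $g$, $j\in\{0,1,2\}$ and $t\ge2$, the class average of $g(Z_u^t)\tilde Y_u^j$ differs from $\mathbb E[g(\mathsf Z_\pm)\mathsf Y_\pm^j]$ by $\prec n^{-\kappa/10}$. This also holds for $t=1$ when $j=0$ or $Y=\Xi^0$.

(b) Let $A$ be as in (P2), with a ball of radius $\ell-1$, and suppose Lemma 6 applies to it. Summing over the sphere of radius $\ell$,
$$\sum_f|Y_{f\to\hat f}|\prec d^\ell\big(\langle|Y(H-A)|\rangle+n^{-\kappa}\big)+\max_w|Y_w(H-A)| .$$

*Proof.* (a) Sample a set $A$ of $\lfloor n^{\kappa/2}\rfloor$ vertices from the class, independently of $H$. Given a tame $H$ on which the size bounds hold, the following occurs with probability at least $1/2$, by (G1), (G4) and Chebyshev's inequality. The set $A$ satisfies the hypotheses of Lemma 6, contains no edge, and avoids the support of $\phi$. Also, the average over $A$ is within $n^{-\kappa/5}$ of the class average.

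In the average over $A$, use stability to replace $(\psi(Z^{t-1}),Y)$ by its vertex values in $H-A$. Given $H-A$, the summands are now independent. Truncate degrees at a power of $\log n$ and apply Hoeffding's inequality. Then replace the Bernoulli edge variables by Poisson ones. Finally, replace the vertex values in $H-A$ by those in $H$. They differ by $\prec n^{-\kappa}$ outside a set of size $\prec n^\kappa d^R$.

Each error is $\prec n^{-\kappa/10}$. Removing the random choice of $A$ at most doubles the failure probability.

For $t=1$, the incoming values are functions of the labels and of the independent $\xi_{w\to u}$, so no replacement is needed. The $\xi_w$ have the same law, and the bounded differences inequality compares the two Poisson expectations.

(b) Replace $Y_{f\to\hat f}$ by $Y_f(H-A)$. Given $A$ and $H-A$, outside vertices join the sphere independently, each with probability $\prec d^\ell/n$. Apply Bernstein's inequality. ∎

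We also need Gaussian approximations. Put $Q_t=d\langle(\Xi^t)^2\rangle$ and $\Gamma_t=d\langle\Xi^t\psi(Z^t)\rangle$. Take $Y=\Xi^{t-1}$ and $y=h^t_\pm+\sqrt{\lambda q_{t-1}}\,\zeta$. With $Q=Q_{t-1}$ and $\Gamma=\Gamma_{t-1}$,
$$
\begin{aligned}
\mathbb Eg(\mathsf Z)&=\mathbb Eg(y)+O(\theta),\\
\mathbb Eg(\mathsf Z)\mathsf Y&=\Gamma\,\mathbb Eg'(y)+O(\theta\sqrt Q),\\
\mathbb Eg(\mathsf Z)\mathsf Y^2&=Q\,\mathbb Eg(y)+\Gamma^2\,\mathbb Eg''(y)+O(\theta Q).
\end{aligned}\tag{14}
$$
The first line is Lindeberg's bound, since $\psi=O(\theta)$ and $p_{\pm w}=(1+O(\theta))d/n$. For the others, write $\psi_w=\psi(Z_w^{t-1})$ and $\nabla_wg(z)=g(z+\psi_w)-g(z)$. Then apply Taylor's formula to the Poisson identities
$$
\begin{aligned}
\mathbb Eg(\mathsf Z)\mathsf Y&=\sum_wp_{\pm w}Y_w\,\mathbb E\nabla_wg(\mathsf Z),\\
\mathbb Eg(\mathsf Z)\mathsf Y^2&=\sum_wp_{\pm w}Y_w^2\,\mathbb Eg(\mathsf Z+\psi_w)+\sum_{w,w'}p_{\pm w}p_{\pm w'}Y_wY_{w'}\,\mathbb E\nabla_w\nabla_{w'}g(\mathsf Z).
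\end{aligned}
$$

## Appendix C. Proof of Lemmas 2 and 3

Lemma 3 is trivial at time $0$. If it holds up to some time, then Lemma 4(b) and induction on $|S|$ give (12) for a further $c\log n$ steps, with a fixed $c>0$. Boundedly many such extensions reach $T$. It therefore suffices to remove the factor $n^\alpha$ from (12).

Below, $\ell=\lceil\iota\log n\rceil$ with $\iota>0$ arbitrarily small.

**Step 1: path weights.** Lemma 7(a) and (14) give (6). In particular $q_t=\mathcal Q(h^t,q_{t-1})+O(\theta)$. The map $\mathcal Q$ is Lipschitz in $q$, and it contracts near the noisy and informative states. For small $\eta_1$ and large $d$, we get $|q_t-\bar q_t|\le\eta_0$. Hence at good times
$$\mathcal R(h^t,q_{t-1})\le(1-4\eta)\varrho_t .\tag{15}$$

Let $A_0$ be a hull and $w\in\partial A_0$. The ball of radius $\ell$ around $w$ in $H-A_0$ is a tree. For a vertex $f$ at depth $\ell$, let $c_f^t$ be the product of $|\psi'|$ over the $\ell$ messages from $f$ to $w$, taken at times $t-\ell,\dots,t-1$. Define $\tilde c_f^t$ in the same way from $w$ to $f$. We claim that
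$$\sum_f(c_f^t)^2+\sum_f(\tilde c_f^t)^2\prec(1-\eta)^{2\ell}(\Lambda_t/\Lambda_{t-\ell})^2 .\tag{16}$$

At positive times, coordinates with the same sender differ by $O(\theta)$, and $|\psi'|^2\le(1+O(\theta))\theta^2\operatorname{sech}^4$. Each sum is thus at most $(1+O(\theta))^\ell Y^\ell_{w\to\hat w}$, where
$$Y^0=\mathbf 1,\qquad Y^b=\theta^2\operatorname{sech}^4(Z^{t_b})\,BY^{b-1},$$
and the $t_b$ are consecutive times, increasing or decreasing. We replace the factor $\operatorname{sech}^4$ by $1$ when $t_b\le1$ or $b=\ell$.

By (G1), $Y^b\prec\lambda^b$. Lemma 6 with $S=\emptyset$ applies to every message in the backward tree of a boundary vertex, so $Y^b$ is stable. The Poisson formula gives
$$\mathbb E\Big[\operatorname{sech}^4(\mathsf Z)\sum_wN_wY_w\Big]=(1+O(\theta))\,d\langle Y\rangle\,\mathbb E\operatorname{sech}^4\mathsf Z .$$
By Lemma 7(a) and (15), the average $\langle Y^b\rangle$ grows by a factor at most $((1-3\eta)\varrho_{t_b})^2$, up to negligible errors. The exceptions are boundedly many steps, where the factor is at most $2\lambda$.

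Now bound the weights on the top $\ell_0=\lceil\eta_3\ell\rceil$ levels by one and use Lemma 7(b):
$$Y^\ell_{w\to\hat w}\prec\lambda^{\ell_0}(1-3\eta)^{2(\ell-\ell_0)}(\Lambda_t/\Lambda_{t-\ell})^2+\theta^{2\ell_0}\lambda^\ell .$$
Taking $\eta_3$ small and then $d$ large proves (16).

We now use induction on $k=|S|$. Assume the bound without loss for all lower orders, so that $\Delta^t\prec\mathcal E_S^t$ in (9). Assume the bound for order $k$ with a factor $n^\beta$, where $0\le\beta\le\alpha$. Lemma 4(a) covers $t\le t_S$.

**Step 2: mean squares.** Apply Lemma 7(a) and (14), with $g=\operatorname{sech}^4$ and with $g=\tanh\operatorname{sech}^2$. For $t>t_S$ and $\mathcal R=\mathcal R(h^t,q_{t-1})$, this gives
$$
\begin{aligned}
\sqrt{Q_t}&\le\big(\mathcal R+O(|\theta|^{1/2})\big)\sqrt{Q_{t-1}}+O(|\Gamma_{t-1}|)+\mathrm{err},\\
|\Gamma_t|&\le\mathcal R\,|\Gamma_{t-1}|+O(\theta)\sqrt{Q_{t-1}}+\mathrm{err}.
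\end{aligned}
$$
Here $\mathrm{err}\prec\mathcal E_S^t$. For $k=1$ we have $\Delta=0$, and $\mathrm{err}\prec n^{-\kappa/20}\mathcal E_S^t$.

Put $\mathcal N_t=\sqrt{Q_t}+C_1|\Gamma_t|$, with $C_1$ large and independent of $d$. By (15), at good times
$$\mathcal N_t\le(1-\eta)\varrho_t\,\mathcal N_{t-1}+\mathrm{err}.\tag{17}$$
At the other times the factor is $O(1)$. Hence $\mathcal N_t\prec\mathcal E_S^t$. Taking $g=1$ in (14) gives $\langle(X^t)^2\rangle^{1/2}\prec\mathcal E_S^t$. The derivative of the centering term in (4) is also $\prec\mathcal E_S^t$. So for $t>t_S$,
$$\big|X^t-B\big(\psi'(Z^{t-1})X^{t-1}\big)\big|\prec\mathcal E_S^t .\tag{18}$$

**Step 3: remote vertices.** Let $\ell'$ be a fixed multiple of $\ell$ with $d^{(K+1)\ell}|\theta|^{\ell'}\le2^{-\ell}$. Call $u$ *remote* if its ball of radius $\ell'-1$ is a clean tree at distance more than $2R+1$ from the marked vertices. Unroll (18) for $\ell'$ steps, and apply Lemma 7(b) and Step 2 in the leave-out graph. For remote $u$ this gives
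$$|X_u^t|\prec\big(D^{\ell'}+|\theta|^{\ell'}n^\beta\big)\mathcal E_S^t(u).\tag{19}$$
For $t\le t_S+\ell'$, the same bound follows from Lemma 4.

**Step 4: all coordinates.** By Lemma 4 we may assume $t>t_S+2\ell$. Take a hull $A_0$ of the marked vertices and the sender of $i$. Unroll (18) as long as the sender remains in $A_0$, for at most $\ell$ steps. By (G2),
$$|X_i^t|\prec(1+|\theta|^\ell n^\beta)\mathcal E_S^t+\max_{w\in\partial A_0,\ t-\ell\le t'\le t}|X^{t'}_{w\to\hat w}| .$$
Fix $w$ and $t'$, and rename $t'$ as $t$. Unrolling $\ell$ more steps in the tree of Step 1 gives
$$|X^t_{w\to\hat w}|\prec D^\ell\mathcal E_S^t+\sum_fc_f^t\,|X^{t-\ell}_{f\to\hat f}| .$$

Let $A$ consist of $A_0$ and the vertices of this tree at depth less than $\ell$. A short ear of $A$ would extend along the tree to an ear of $A_0$. So $A$ is clean. For the same reason, each $f$ is remote in $H-A$ when marks are placed on other vertices of $\partial A$. Expand $X^{t-\ell}_{f\to\hat f}$ by (13). All marked ports of $S$ lie in $A$, so they belong to the inner blocks $S_1,\dots,S_b$.

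Call $S_l$ *live* if $y_l$ is local and the wave of a marked port of $S_l$ is nonzero at the message defining $\chi_{y_l}$. By separation, each live block has just one such port, and live blocks sit at distinct vertices. Mark their ports $y_l$ in the outer derivative. Each new mark contributes a factor at most $\varepsilon$, which replaces the factor missing from the wave. By Lemma 5, the outer derivative obeys the bounds known for configurations.

There are four kinds of terms. The bounds below include the sum over $f$.

(i) *Some $y_l$ is global, or is local at a vertex with no live block.* In the first case we gain $2d|A|/(n\varepsilon)\le\varepsilon$. In the second we mark $y_l$ and gain $\varepsilon$. This outweighs all factors $n^\alpha$ and $d^\ell$, so these terms total $\prec\mathcal E_S^t$.

In the remaining terms, the inner factors obey their envelopes without loss. For live blocks this is Lemma 4(a), and the other blocks have order less than $k$.

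(ii) *The outer derivative has order less than $k$.* These terms total $\prec d^{(K+1)\ell}\mathcal E_S^t$.

(iii) *The outer derivative has order $k$, and no live block sits at $f$.* By (19), these terms total $\prec\big(d^{(K+1)\ell}D^{\ell'}+2^{-\ell}n^\beta\big)\mathcal E_S^t$.

(iv) *The outer derivative has order $k$, and a live block sits at $f$.* All blocks are singletons. Write the live block at $f$ as $\{j\}$, with boundary port $\phi_f^s$. Since $A_0$ is a hull, every walk of its wave ends with the tree path from $w$ to $f$. Hence $s_j\le s-\ell$, and (G2) and (11) give
$$|\partial_j\chi_f^s|\prec\tilde c_f^s+\varepsilon .$$
By separation, no other marked wave enters this tree. So the other blocks sit on $\partial A_0\cup\{f\}$ and have only polylogarithmically many placements. These terms therefore total
$$\prec n^\beta\mathcal E_S^t\,\max_s\frac{\Lambda_{t-\ell}}{\Lambda_t}\frac{\Lambda_{s-\ell}}{\Lambda_s}\sum_fc_f^t(\tilde c_f^s+\varepsilon)\prec(1-\eta)^{2\ell}n^\beta\mathcal E_S^t ,$$
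by the Cauchy–Schwarz inequality and (16).

**Step 5: conclusion.** Step 4 improves the factor $n^\beta$ to $d^{C\ell}+(1-\eta)^\ell n^\beta$, where $C$ does not depend on $\iota$. After boundedly many repetitions the factor is $d^{C\ell}$. As $\iota$ is arbitrary, $|X^t|\prec\mathcal E_S^t$. This completes both inductions and proves Lemma 3.

Lemma 2(a) was obtained in Step 1, and (P1) makes it uniform in the input.

For Lemma 2(b), by linearity it suffices to consider one global port at time $s$. Then $\mathcal N_s=O(1)$, and at most $k_1$ times are not good. So (17) gives $\mathcal N_t=O(\rho^{t-s})$, and (14) with $g=1$ bounds $\langle|X^t|\rangle$ in the same way.

For $t>s$, apply Lemma 7(a) and the second line of (14) with $g=\operatorname{sech}^2$. Since $g'$ is odd, $\mathbb Eg'(y)=O(\eta_2)$. The contribution is thus $O((\eta_2+|\theta|)\rho^{t-s})$.

For $t=s$, the vector $X^t$ is the indicator of a class. Then (6) gives the main term, with $\nu_t=\lambda\mathbb E\operatorname{sech}^2(\sqrt{\lambda q_{t-1}}\,\zeta)$. At time $0$, the law of large numbers gives $\nu_0=\lambda\mathbb E\operatorname{sech}^2\xi$. The choice of $\eta_0$ ensures $\nu_t\ge\nu+\eta$ for $t>k_1$. ∎
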